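\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\LL{\mathbb{L}}
\def\CP{\mathbb{CP}}
\def\GG{\mathcal{G}}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\om{\omega}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Analytic Haefliger structures]{Real-analytic Haefliger structures, triangular models and a converse to Bott's vanishing theorem}
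\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which vector bundles are normal to a real-analytic Haefliger structure. In odd codimension $q\ge3$, we prove that it suffices for the rational Pontryagin classes to vanish above degree $2q$ at the level of cochains, the base being any CW complex. Over a formal manifold, or a manifold of dimension at most $4q+1$, this condition is also necessary, and a bundle is normal to an analytic structure as soon as it is normal to a smooth one. In particular, on an open manifold, every field of $k$-planes of odd codimension $q\geq 3$ with $k\le q+1$ is homotopic to an analytic foliation. The proof uses explicit models with triangular holonomy. It uses neither the Mather--Thurston theorem nor the simplicity of diffeomorphism groups.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We prove a converse to Bott's vanishing theorem in odd codimension. The Haefliger structures that it provides are real-analytic.

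\begin{thm}\label{main}
Let $q\ge3$ be odd, and let $\nu$ be a real vector bundle of rank $q$ over a CW complex. Assume that $\nu$ satisfies Bott's condition over $\Q$. Then $\nu$ is the normal bundle of a real-analytic Haefliger structure of codimension $q$.
\end{thm}

Let $\Ga_q^\om$ be the groupoid of germs of analytic diffeomorphisms of $\R^q$. Following \cite{haef70,haef71}, the conclusion means that the classifying map of $\nu$ lifts through the normal bundle map
$$B\Ga_q^\om\longrightarrow BO(q).$$
The homotopy fibre of this map is denoted by $B\overline\Ga{}_q^\om$.

To state the hypothesis, set $n=\lfloor q/2\rfloor$ and $P=\Q[p_1,\dots,p_n]$, with $p_i$ in degree $4i$. Let $P\otimes\La V$ be the relative minimal Sullivan model of the projection $P\to P/P^{>2q}$ (see \cite{fht}). For a space $B$ and for $\Bbbk=\Q$ or $\R$, let $A_{PL}(B;\Bbbk)$ be Sullivan's algebra of polynomial forms.

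\begin{defn}\label{bott-cond}
A bundle $\nu$ of rank $q$ over $B$ satisfies \emph{Bott's condition over $\Bbbk$} if a morphism $P\to A_{PL}(B;\Bbbk)$ representing its Pontryagin classes extends to a morphism of differential algebras $P\otimes\La V\to A_{PL}(B;\Bbbk)$.
\end{defn}

The choice of representatives does not matter. The condition says that the Pontryagin monomials of degree $>2q$ vanish, coherently with the relations between them. Over $\R$, it holds for the normal bundle of every smooth Haefliger structure. This is Bott's theorem \cite{bott}, together with Shulman's refinement on Massey products \cite{shulman}. In a wide range the field plays no role, and we get a complete answer.

\begin{thm}\label{iff}
Let $q\ge3$ be odd, and let $\nu$ be a bundle of rank $q$ over a manifold $M$. Assume that $\dim M\le4q+1$, or that $M$ is rationally formal. The following are equivalent:
\begin{enumerate}
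\item $\nu$ is normal to an analytic Haefliger structure;
\item $\nu$ is normal to a $C^\infty$ Haefliger structure;
\item $\nu$ satisfies Bott's condition over $\R$.
\end{enumerate}
If $M$ is formal, or if $\dim M\le2q+4$, they are also equivalent to:
\begin{enumerate}
\item[(4)] the Pontryagin monomials of $\nu$ of degree $>2q$ vanish in $H^*(M;\R)$.
\end{enumerate}
\end{thm}

The question comes from the regularization theorems. A plane field on an open manifold is homotopic to an analytic foliation if and only if its normal bundle is normal to an analytic Haefliger structure (Haefliger \cite{haef70,haef71}). In class $C^\infty$ and codimension at least two, the same is true on every manifold (Thurston \cite{thurston-cmh}). Hence Theorems \ref{main} and \ref{iff} give the following.

\begin{cor}\label{fol}
Let $\tau$ be a field of $k$-planes of odd codimension $q\ge3$ on a manifold $M$.
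\begin{enumerate}
\item If $TM/\tau$ satisfies Bott's condition over $\Q$, then $\tau$ is homotopic to a $C^\infty$ foliation, and to an analytic foliation when $M$ is open. The hypothesis always holds when $k\le q+1$.
\item If $M$ is open, and is formal or of dimension at most $4q+1$, then $\tau$ is homotopic to an analytic foliation if and only if it is homotopic to a smooth one.
\end{enumerate}
\end{cor}

Let us compare with earlier work. In codimension one the normal bundle is no obstacle, because a line bundle is flat, and the whole problem lies in the regularization. Laudenbach and Meigniez \cite{lm} treat it in dimension three by means of explicit models, without Mather's homology equivalence. In higher codimension the remaining problem is the existence of the Haefliger structure. We approach it in the same spirit.

Haefliger proved that $B\overline\Ga{}^\om_q$ is $(q-1)$-connected \cite{haef71}, which settles the analytic problem over complexes of dimension $q$. In class $C^\infty$, Thurston deduced from the simplicity of diffeomorphism groups that the corresponding fibre is $(q+1)$-connected \cite{thurston-bams}, which settles dimension $q+2$. As far as we know, these are the best general existence results in the literature. Haefliger and Thurston conjectured that the smooth fibre is $2q$-connected; see \cite{nariman} for an account. This conjecture predicts the smooth case of the bound $k\le q+1$ above. For examples of foliations with non-zero Pontryagin classes, beginning with Morita's in codimension two, see \cite[\S5]{hurder}. The smooth theory relies on bump functions, which are not available to us.

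Here are three more consequences. The last one answers, in odd codimension, a question of Vogt recorded in \cite[\S2]{nariman}.

\begin{cor}\label{more}
\begin{enumerate}
\item If $\nu$ has even rank $q\ge2$ and satisfies Bott's condition over $\Q$, then $\nu\oplus\R$ is normal to an analytic Haefliger structure.
\item For odd $q\ge3$, the kernel of $P\to H^*(B\Ga_q^\om;\Q)$ is exactly $P^{>2q}$.
\item For odd $q\ge3$, the natural map $SO(q)\to B\overline\Ga{}_q^\om$ is null-homotopic.
\end{enumerate}
\end{cor}

Our converse is incomplete in two respects. In even codimension we lose one unit. On a non-formal manifold of dimension larger than $4q+1$, we do not know whether the real condition, which is necessary, is sufficient. We also prove nothing about the connectivity of Haefliger's spaces.

\medskip
We now explain the models. The circle bundle over $\CP^m$ can be given a holonomy made of rotations whose angles depend on $m$ transverse variables. Adding the two variables of the associated plane bundle, one reaches $\CP^{m+1}$. Thus $\CP^{2b}$ costs $2b+1$ variables, one more than Bott's theorem requires. A product of such spaces would waste one variable for each factor.

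The wasted variable can be used again. Enlarge the holonomy in the plane just added, so that it contains translations and dilations. Then the constant function $1$ becomes null-homologous among analytic functions. This is all that is needed for the plane to serve as the first variable of the next circle bundle. In the end a single variable is wasted, and in odd codimension Bott's bound leaves room for exactly one.

Several tools are borrowed. Killing homology by a dilation is a classical device in the homology of affine groups (see e.g.\ \cite{ns}). The homology of \'etale groupoids is due to Crainic and Moerdijk \cite{cm}. The use of flat bundles to deal with torsion goes back to Milnor \cite{milnor} and Friedlander--Mislin \cite{fm}; we use it through the decomposition of Jackowski, McClure and Oliver \cite{jmo}.

\medskip
In section \ref{groupoids} we prove the vanishing theorem which replaces bump functions. The models are built in section \ref{models}, and the cycles that they carry in section \ref{cycles}. In section \ref{skeleton} they are assembled in codimension $q$ and compared with the universal base $Y$ for Bott's condition. This yields a lift of $Y$ in a linear, rational sense, which is turned into a true lift in section \ref{flat}. The other statements are deduced in section \ref{conseq}.

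Chains and exterior powers are over $\Q$ unless otherwise stated. Signs follow the Koszul rule. We write $\Cyl(U\leftarrow V\to W)$ for the double mapping cylinder of complexes.

\section{\'Etale groupoids and polyharmonic coefficients}\label{groupoids}

A \emph{groupoid of dimension $k$} will be an \'etale groupoid $\GG$ with $\R^k$ as space of objects, whose arrows act by analytic orientation-preserving germs. The action need not be faithful. Let $\GG_r$ be the space of strings of $r$ composable arrows. Let $|\GG|$ be the simplicial set whose $r$-simplices are the continuous maps $\si:\Delta^r\to\GG_r$. It is a model for the classifying space of $\GG$.

For a $\GG$-sheaf $\FF$, let $\FF(\si)$ be the group of sections over $\Delta^r$ of the pullback of $\FF$. The arrows identify the $r+1$ possible pullbacks. These groups form a coefficient system on $|\GG|$: a section restricts to the faces. For any coefficient system $\FF$, or complex of such, let $C(\GG;\FF)$ be the normalized total complex of $\bigoplus_\si\FF(\si)$. We denote by $\OO$ the sheaf of real-analytic functions, and by $\La\OO$ the system $\si\mapsto\La_\Q(\OO(\si))$, with $\La^j$ placed in degree $j$.

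\begin{lemma}\label{duality}
For a $\GG$-sheaf $\FF$ of $\Q$-vector spaces, $C(\GG;\FF)$ computes the homology of $\GG$ with coefficients in $\FF$ in the sense of \cite{cm}, shifted by $k$.
\end{lemma}

\begin{proof}
By the Eilenberg--Zilber theorem, $C(\GG;\FF)$ is equivalent to the total complex of the singular complexes of the manifolds $\GG_r$, with coefficients in $\FF$. The homology of \cite{cm} is the total complex of the $R\Gamma_c(\GG_r;\FF)$.

Call \emph{ball} an open subset of $\GG_r$ which every vertex map sends diffeomorphically onto a contractible open set. Balls form a basis, and face maps send balls to balls. On $\GG_r$, the sheaf $\FF$ has a left resolution with terms
$$\bigoplus_{U_0\subset\dots\subset U_s}\Q_{U_0}\otimes\FF(U_s),$$
where the $U_i$ are balls and $\Q_U$ is the constant sheaf extended by zero. Both theories commute with direct sums and have long exact sequences; for the singular one this follows from barycentric subdivision. On $\Q_U$ they give $H_*(U)$ and $H_c^{k-*}(U)$ respectively, that is, $\Q$ in degree zero. So both are computed by the double complex $\bigoplus_r\bigoplus_{U_0\subset\dots\subset U_s\subset\GG_r}\FF(U_s)$.
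\end{proof}

Let $\LL$ be the groupoid of the action of the discrete group $\R$ on the line by translations. Its coordinate is $t$. Setting $t=0$ and pulling back functions by the projection gives maps
$$\iota:C(\GG;\La^j\OO)\to C(\GG\times\LL;\La^j\OO).$$

\begin{lemma}\label{line}
For $j\ge1$ there is an operator $h$ of degree one, natural in $\GG$, such that $dh+hd=\iota$. For $j=1$, it sends chains with constant coefficients to chains with coefficients in $\R\oplus\R t$.
\end{lemma}

\begin{proof}
Since $1=(t+1)-t$, there is a chain $\eta\in C_1(\LL;\R\oplus\R t)$ whose boundary is the origin with coefficient $1$. Let $h$ be the cross product with $\eta$, for the pairing of coefficients
$$g\otimes(f_1\wedge\dots\wedge f_j)\longmapsto\frac1j\sum_{a=1}^jf_1\wedge\dots\wedge(gf_a)\wedge\dots\wedge f_j .$$
For $g=1$ this pairing is the identity, whence the formula.
\end{proof}

Let $G$ be a $\GG$-sheaf of groups acting on a fibre $E$ by maps which depend analytically on $x\in\R^k$. We get a groupoid over $\R^k\times E$. Its arrows are the triples $(\gamma,g,z)$, where $\gamma:x\to x'$ is an arrow of $\GG$, $g\in G_x$ and $z\in E$; such a triple goes from $(x,z)$ to $(x',g(x)z)$. We call it the \emph{extension of $\GG$ by $(G,E)$}.

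The first example is $E=\C$ and $G_\ell=(\OO\otimes\C)\rtimes(\OO\times\R)$, where $(v,f,c)$ acts by
\begin{equation}\label{left}
z\longmapsto e^{2\pi(c+if(x))}z+v(x).
\end{equation}
The extension is denoted by $\GG_\ell$. Let $\HH\subset\OO$ be the sheaf, on $\R^k\times\C$, of the analytic germs killed by some power of the Laplacian $\Delta$ in the variable $z$. The maps (\ref{left}) are similarities in $z$, so $\HH$ is a $\GG_\ell$-sheaf.

\begin{prop}\label{acyclic}
The complex $C(\GG_\ell;\HH)$ is acyclic.
\end{prop}

\begin{proof}
We may use complex-valued functions, since the real ones form a direct summand. By Lemma \ref{duality} we may use the homology of \cite{cm}. The projection $\GG_\ell\to\GG$ has a Leray spectral sequence, in which the stalks of the coefficient sheaves are the homology groups of the comma groupoids \cite[\S4]{cm}. The comma groupoid at $x$ is Morita equivalent to the action of the discrete group $G=(G_\ell)_x$ on $\{x\}\times\C$. So it is enough to prove that
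$$H_*(G;\mathbf K)=0,\qquad\text{where }\ \mathbf K=R\Gamma_c(\{x\}\times\C;\HH).$$
Let $R$ be the ring of complex-valued analytic germs at $x$.

First let $L\subset\Q[i]$ be a lattice of constant translations. It acts freely and properly, so $H_*(L;\mathbf K)=H^{-*}(\C/L;\HH)$. Let $\mathcal S$ be the sheaf on $\C$ of germs of smooth functions of $(x',z)$ which are holomorphic in $x'$, for $x'$ near $x$ in $\C^k$. It is a fine sheaf. Let $\HH_m\subset\HH$ be the kernel of $\Delta^m$. On $\{x\}\times\C$ the sequence
$$0\to\HH_m\to\mathcal S\xrightarrow{\ \Delta^m\ }\mathcal S\to0$$
is exact. Indeed, surjectivity follows by convolution with a fundamental solution in $z$. An element of the kernel is killed by the elliptic operator $\Delta^m+\Delta_{x'}^m$, hence is analytic.

On the torus $\C/L$, Fourier series show that the kernel and the cokernel of $\Delta^m$ are both $R$. The inclusion $\HH_m\subset\HH_{m+1}$ induces the identity on the kernel. On the cokernel it induces $\Delta$, which is zero there. Passing to the limit, $H^*(\C/L;\HH)$ is $R$ in degree $0$ and vanishes in the other degrees.

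For $L\subset L'$, the induced map on homology is summation along the fibres of $\C/L\to\C/L'$. It is multiplication by the index. Hence $H_*(\Q[i];\mathbf K)$ is concentrated in degree $0$, where it is a copy $R'$ of $R$. The dilation $\delta:z\mapsto2z$ carries the constant $1$ on $\C/L$ to the constant $1$ on $\C/2L$. Therefore it acts on $R'$ as multiplication by $4$.

Let $U\subset G$ be the normal subgroup of all the translations $v$. We have $\delta v\delta^{-1}=2v$, and $\delta$ acts on $R'$ by a scalar. Hence $U$ acts trivially on $R'$, and
$$H_j(U;\mathbf K)=\La^j(U/\Q[i])\otimes R'.$$
On this space $\delta$ acts as $2^{j+2}$, so $\delta-1$ is invertible. As $G/U$ is abelian, $\delta$ acts trivially on $H_*(G/U;H_j(U;\mathbf K))$, which must therefore vanish. The Hochschild--Serre spectral sequence concludes.
\end{proof}

\section{Triangular models}\label{models}

A \emph{system} $N$ of dimension $k$ is a diagram of groupoids of dimension $k$, indexed by a finite poset. Its functors are required to be analytic orientation-preserving local diffeomorphisms on the objects. We define $|N|$ and $C(N;\FF)$ as homotopy colimits over the poset. Our posets will be products of copies of $\{\ell\leftarrow m\to r\}$, and we use iterated double mapping cylinders. Taking germs gives a map $|N|\to B\Ga_k^\om$. The constructions of section \ref{groupoids} apply to systems, groupoid by groupoid.

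A \emph{marking} of $N$ is a natural automorphism of the identity functor of each of its groupoids. It must be continuous, act by identity germs, and be preserved by the functors of the system. A marking defines an action of the simplicial group $B\Z\simeq S^1$ on $|N|$. Through the shuffle product, the generator of $C_1(B\Z)$ then acts on $C(N;\Q)$ and $C(N;\OO)$ as an operator $\ep$ of degree one, with $\ep^2=0$ and $d\ep+\ep d=0$. The operator $h$ of Lemma \ref{line} anticommutes with $\ep$.

\subsection*{Adding a plane.}
Let $M$ be a system. We have already defined its extension $M_\ell$. Let $M'_m$ and $M'_r$ be its extensions by the groups
$$G'_m=\OO\times\Z\ \subset\ G'_r=(\OO\rtimes\R_{>0})\times\Z,$$
acting on a line with coordinate $\theta$. Here $(f,\lambda,\mu)$ acts by $\theta\mapsto\lambda\theta+f(x)$, so that the integer $\mu$ acts trivially. Set
$$M_m=M'_m\times\LL,\qquad M_r=M'_r\times\LL,$$
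and identify their fibre with $\C$ by $w=t+i\theta$. We have an inclusion $M_m\to M_r$. We also have a functor $M_m\to M_\ell$. On the objects it is $z=e^{2\pi w}$. It sends $(f,\mu)\in G'_m$, together with the translation $c$ of $\LL$, to $(0,f+\mu,c)\in G_\ell$.

\begin{defn}
$\Theta(M)$ is the system $M_\ell\leftarrow M_m\to M_r$.
\end{defn}

Its dimension is $\dim M+2$. It inherits the markings of $M$. It has a new marking, given by $f=1$ in $M_\ell$ and by $\mu=1$ in $M_m$ and $M_r$. Geometrically, $\Theta(M)$ is a Thom construction. The piece $M_\ell$ carries a plane bundle with a universal foliated rotation angle. Away from the zero section, polar coordinates turn rotations into translations, and in $M_r$ these are killed by dilations.

A \emph{stabilization} $M\to M^+$ is a morphism of systems $M\times\R^s\to M^+$ which is the identity on the objects, up to the order of the coordinates. Here $\R^s$ has only identity arrows, and the poset of $M$ embeds in that of $M^+$. A stabilization induces maps on chains, by setting the new coordinates equal to zero and pulling back coefficients by the projection. It also induces a stabilization $\Theta(M)\to\Theta(M^+)$. There are natural stabilizations $M\to M\times\LL$ and $M\to\Theta(M)$; the second one is the inclusion of $M\times\C$ in $M_r$.

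\subsection*{The models.}
For $b\in\N^i$, define a system $N_b$ by induction on $i$:
$$N_{()}=\LL,\qquad N_{(b,0)}=N_b,\qquad N_{(b,\beta)}=\Theta\bigl(N_b\times\LL^{2\beta-2}\bigr)\quad(\beta\ge1).$$
Its dimension is $2|b|+1$, where $|b|=\sum b_j$. We write its space of objects as
$$\R\times\C^{I(b)},\qquad I(b)=\{(j,s):1\le s\le b_j\}.$$
The plane $(j,1)$ is the one added by $\Theta$, and is called a \emph{head}. Each of the other planes $(j,s)$ is a factor $\LL^2$. There is one marking for each head.

The stabilizations above make $b\mapsto N_b$ a functor on the poset $\N^i$. All the maps occurring in $N_b$ are triangular. The initial line and the planes other than heads are only translated by constants. The image of the head $(j,1)$ depends only on the initial line and on the planes $(j',s)$ with $j'\le j$.

\section{Cycles carried by the models}\label{cycles}

For $b\in\N^i$, let $\La_b$ be the exterior algebra on generators $\ep_j$ of degree one, indexed by the $j$ such that $b_j>0$. A \emph{complex over $\N^i$} is a family of differential graded $\La_b$-modules $K_b$, with transitive $\La_b$-linear chain maps $K_b\to K_{b'}$ for $b\le b'$. The derived category is obtained by inverting the maps which are quasi-isomorphisms for each $b$. Examples are $C(N;\Q)$ and $C(N;\OO)$, whose values at $b$ are $C(N_b;\Q)$ and $C(N_b;\OO)$.

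Let $S_m$ be the free $\La[\ep]$-module on $e_0,\dots,e_m$, with $\deg e_a=2a$, $de_0=0$ and $de_a=\ep e_{a-1}$. It is the cellular complex of the sphere $S^{2m+1}$ with its Hopf action. Set
$$Q_b=\bigotimes_{b_j>0}S_{2b_j}.$$
This is a complex over $\N^i$, the inclusion of a new factor being given by $e_0$. It is built by attaching successively the free generators $e_{a_1}\otimes\dots\otimes e_{a_i}$, each one at the smallest $b$ such that $a\le2b$. Hence every morphism from $Q$ in the derived category is represented by an actual map, and an actual map from $Q$ to an acyclic complex is null-homotopic.

\begin{prop}\label{key}
For every $i$ there is a commutative diagram of complexes over $\N^i$
$$\xymatrix{Q\ar[r]&K\ar[r]\ar[d]&C(N;\Q)\ar[d]\\&A\ar[r]&C(N;\OO)}$$
in which $A$ is acyclic, the right vertical arrow is the inclusion of the constants, and $Q\to C(N;\Q)$ preserves the augmentations.
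\end{prop}

\begin{proof}
For $i=0$, take $Q=K=\Q$ and $A=\Cone\Q$, mapped to $C(\LL;\OO)$ by the chain $\eta$ of Lemma \ref{line}.

Assume that the diagram is given for $i$. We build it over $\N^i\times\N$. At $(b,0)$ we keep the given one. At $(b,\beta)$ with $\beta\ge1$, we write $M=N_b\times\LL^{2\beta-2}$, and $\ep$ for the operator of the new marking.

\subsection*{First step: the constants are still null-homologous.}
Set
\begin{align*}
K_{(b,\beta)}&=\Cyl\bigl(C(M_\ell;\Q)\leftarrow C(M'_m;\Q)\to C(M'_r;\Q)\bigr),\\
A_{(b,\beta)}&=\Cyl\bigl(C(M_\ell;\HH)\leftarrow\Cone C(M'_m;\Q)\to\Cone C(M'_r;\OO)\bigr).
\end{align*}
The left arrow of the second line needs a word. The operator $h$ of Lemma \ref{line} extends the map $C(M'_m;\Q)\to C(M_m;\R\oplus\R t)$ to the cone. Under $M_m\to M_\ell$, the function $t$ becomes $\frac1{2\pi}\log|z|$, which is harmonic. So we do land in $C(M_\ell;\HH)$.

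The complex $A_{(b,\beta)}$ is acyclic, by Proposition \ref{acyclic}. Using $h$ on both cones, we get a map $A_{(b,\beta)}\to C(\Theta(M);\OO)$. The inclusions of $M'_m$ and $M'_r$ at $t=0$ give a map $K_{(b,\beta)}\to C(\Theta(M);\Q)$. The square commutes, and everything is natural under the stabilizations of $M$.

The transition maps from $(b,0)$ to $(b,\beta)$ are the composites
\begin{align*}
&K_b\to C(N_b;\Q)\to C(M'_r;\Q)\subset K_{(b,\beta)},\\
&A_b\to C(N_b;\OO)\to C(M'_r;\OO)\subset A_{(b,\beta)}.
\end{align*}
Thus the square is built over $\N^{i+1}$. It remains to map $Q$ to $K$.

\subsection*{Second step: a foliated circle bundle.}
Let $\ep$ act on $\La\OO$ as the exterior product with the constant function $1$. We construct maps of degree $2a$,
$$y_a:Q_b\to C(N_b\times\LL^{a-1};\La^a\OO)\qquad(a\ge1),$$
natural in $b$ and $\La_b$-linear, such that
\begin{equation}\label{rec}
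[d,y_a]=\ep\,y_{a-1}.
\end{equation}
Here $y_0$ is the given map $Q_b\to C(N_b;\Q)$, and stabilizations are omitted from the notation.

The map $\ep y_0$ is $y_0$ followed by the inclusion of the constants in $\OO$. It factors through the acyclic complex $A$. So it has a null-homotopy $y_1$, which needs no new variable. This is where a variable is saved. Next, if $y_a$ satisfies (\ref{rec}), then $\ep y_a$ is a cycle, because $\ep^2=0$. By Lemma \ref{line}, we may take $y_{a+1}=h\,\ep\,y_a$.

The system $M$ has $2\beta-2$ factors $\LL$ besides $N_b$. Hence $y_0,\dots,y_{2\beta-1}$ define an $\ep$-linear chain map
\begin{equation}\label{gauge}
Q_b\otimes S_{2\beta-1}\longrightarrow C(M;\La\OO),
\end{equation}
natural in $(b,\beta)$. Its component in $\La^0\OO=\Q$ is $y_0$ tensored with the augmentation of $S_{2\beta-1}$.

\subsection*{Third step: the Thom construction.}
Consider an extension of a groupoid $\GG$ by $(G,E)$, with $E$ contractible. Forgetting $E$ does not change the homotopy type. What remains is the diagonal of the bisimplicial set $\coprod_\si BG(\si)$, where $\si$ runs over the simplices of $|\GG|$. By the shuffle map, its chain complex is quasi-isomorphic to $C(\GG;C_*BG)$, naturally and compatibly with the markings. Therefore
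$$K_{(b,\beta)}\simeq C\bigl(M;\Cyl(C_*BG_\ell\leftarrow C_*BG'_m\to C_*BG'_r)\bigr).$$

The dilation $\lambda=2$ acts on $H_j(\OO(\si))=\La^j\OO(\si)$ as $2^j$. Hence the projection $G'_r(\si)\to\R_{>0}\times\Z$ is a rational homology equivalence. Its restriction to $G'_m(\si)$ factors through $\Z$. On the other side, $G'_m(\si)$ maps into the subgroup $\OO(\si)$ of $G_\ell(\si)$. So, in the derived category, the cylinder above receives a natural map from
$$\Cyl\bigl(C_*B\OO\leftarrow C_*B(\OO\times\Z)\to C_*B\Z\bigr).$$
For an abelian group $W$, the formula $[w_1|\dots|w_j]\mapsto\frac1{j!}w_1\wedge\dots\wedge w_j$ defines a natural quasi-isomorphism of algebras $C_*BW\to\La(W\otimes\Q)$. We thus obtain a natural morphism to $K_{(b,\beta)}$ from
$$J_{(b,\beta)}=C\bigl(M;\Cyl(\La\OO\leftarrow\La[\ep]\otimes\La\OO\to\La[\ep])\bigr).$$
The left arrow is the action of $\ep$, and the right one is induced by the projection onto $\La^0\OO$. At $(b,0)$, give all the complexes in this zigzag the value $K_b$, mapped into the right end of the cylinder. The result is a morphism $J\to K$ in the derived category over $\N^{i+1}$.

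Now set $\Sigma_0=\Q$ and
$$\Sigma_\beta=\Cyl\bigl(S_{2\beta-1}\leftarrow\La[\ep]\otimes S_{2\beta-1}\to\La[\ep]\bigr)\qquad(\beta\ge1).$$
By (\ref{gauge}) and the remark following it, we have a map $Q_b\otimes\Sigma_\beta\to J_{(b,\beta)}$ of complexes over $\N^{i+1}$.

The complex $\Sigma_\beta$ is that of the join of $S^{4\beta-1}$ with a circle. Its homology lies in degrees $0$ and $4\beta+1$. Send $e_0$ to the generator of $\Sigma_0$. Suppose that $S_{2\beta-2}$ has been mapped to $\Sigma_\beta$. The boundaries prescribed for $e_{2\beta-1}$ and $e_{2\beta}$ are cycles of degrees $4\beta-3$ and $4\beta-1$, so they bound in $\Sigma_\beta$. We get compatible maps $S_{2\beta}\to\Sigma_\beta$.

The composite $Q_{(b,\beta)}\to Q_b\otimes\Sigma_\beta\to J_{(b,\beta)}\to K_{(b,\beta)}$ is a morphism in the derived category. Represent it by an actual map. It preserves the augmentations, as each step does.
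\end{proof}

\section{From the models to the universal base}\label{skeleton}

From now on $q=2n+1$. We write $\R^q=\R\times\C^n$, and $T\subset SO(q)$ for the diagonal torus.

For a space $B$ equipped with a bundle of rank $q$, let $\Fr(B)$ be the associated principal $O(q)$-bundle. Its chain complex is a module over $C_*O(q)$, augmented to the trivial module $\Q$. By a \emph{correspondence} from $B$ to $B'$ we mean a morphism
$$C_*\Fr(B)\to C_*\Fr(B')$$
in the derived category of these modules which preserves the augmentations. Correspondences can be composed. A map $B\to B'$ covered by a bundle map gives one. It also gives a correspondence from $B'$ to $B$ in the following two cases:
\begin{itemize}
\item it is a finite covering (divide the transfer by the degree);
\item it is a rational homology equivalence and the bundle is oriented (it then induces a quasi-isomorphism on frame bundles).
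\end{itemize}

\subsection*{The universal base.}
The spatial realization of $P$ is the rationalization of $BSO(q)$. Let $Y^+\to BSO(q)$ be the pullback of the realization of $P\to P\otimes\La V$. Since $V$ starts in degree $2q+1$, the space $Y^+$ is simply connected. Since $2q=4n+2$, we have
$$H^*(Y^+;\Q)=P/P^{>2q}=P/P^{>4n}.$$
As $q$ is odd, $O(q)=SO(q)\times\{\pm1\}$. Set $Y=Y^+\times B\{\pm1\}$, a space over $BO(q)$. By Sullivan's adjunction, a bundle satisfying Bott's condition over $\Q$ is pulled back from $Y$. So Theorem \ref{main} amounts to lifting $Y$ to $B\Ga_q^\om$.

\subsection*{The space $Z$.}
A \emph{labelling} is a pair $c=(b,\kappa)$, where $b\in\N^n$ and $\kappa:I(b)\to\{1,\dots,n\}$ is an injection. In particular $|b|\le n$. The labellings form a finite poset under extension.

Use $\kappa$ to place the planes of $N_b$ among those of $\R\times\C^n$, and take the product with the unused planes. This gives a system $N_c$ of dimension $q$, which is a functor of $c$. Its markings generate a free abelian group $\Z^c\subset\Z^n$, indexed by the positions of the heads. This group acts freely on the arrows. Set
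$$Z=\hocolim_c\,|N_c/\Z^c|,\qquad\bar Z=\hocolim_c\,B\Z^n\times_{B\Z^c}|N_c|.$$
The space $Z$ carries an analytic Haefliger structure of codimension $q$. The space $\bar Z$ is a principal bundle over $Z$ with group $B\Z^n\simeq T$.

\begin{lemma}\label{normal}
The normal bundle over $Z$ is associated with $\bar Z$ by the inclusion $T\subset O(q)$.
\end{lemma}

\begin{proof}
The Jacobian matrices of the arrows and functors of $N_c$ lie in a block triangular group $\mathcal T_c$, described at the end of section \ref{models}. Its diagonal part $\mathcal D_c$ is a product of copies of $GL_2^+(\R)$, one for each head. Both groups increase with $c$. The inclusion $\mathcal D_c\to\mathcal T_c$ and the projection $\mathcal T_c\to\mathcal D_c$ are homotopy equivalences, natural in $c$. Hence the normal bundle is isomorphic to the bundle defined by the diagonal blocks.

In $N_c$, each diagonal block has a preferred lift to the universal cover of $GL_2^+(\R)$. Its angle, counted in turns, is $f$ in the piece $\ell$, is $\mu$ in the pieces $m$ and $r$, and is $\theta$ for the functor $w\mapsto e^{2\pi w}$. These lifts are compatible with composition, and the marking goes to the generator of the fundamental group. This identifies $\bar Z$ with the torus bundle of the diagonal blocks.
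\end{proof}

\begin{prop}\label{corr}
There is a correspondence from $Y$ to $Z$.
\end{prop}

\begin{proof}
For a labelling $c=(b,\kappa)$, let $F_c\subset(\CP^\infty)^n=BT$ be the following product. Its factor number $\kappa(j,1)$ is $\CP^{2b_j}$, for each $j$ with $b_j>0$. Its other factors are points. Let $F=\hocolim_cF_c$, equipped with the bundle $\R\oplus L_1\oplus\dots\oplus L_n$ coming from $BT$.

The torus bundle over $F_c$ is induced from $\prod_{b_j>0}S^{4b_j+1}$, whose cellular complex is $Q_b$. Take the map $Q_b\to C(N_b;\Q)$ of Proposition \ref{key}, for $i=n$. Extend the scalars from $\La_b$ to $\La[\ep_1,\dots,\ep_n]\simeq C_*T$, by means of $\kappa$, and take the homotopy colimit over $c$. We get an augmented morphism of $C_*T$-modules from the chains of the torus bundle over $F$ to $C_*\bar Z$. Extending the scalars to $C_*O(q)$ and using Lemma \ref{normal}, we get a correspondence from $F$ to $Z$.

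The finite group $\Pi=(\{\pm1\}^n\rtimes\mathfrak S_n)\times\mathfrak S'_n$ acts on $F$. The signs act by complex conjugation on the factors of $(\CP^\infty)^n$. The group $\mathfrak S_n$ permutes these factors and the values of $\kappa$. The second symmetric group $\mathfrak S'_n$ permutes the indices $j$ of $b$, and acts trivially on $(\CP^\infty)^n$. The action lifts to the bundle. It preserves the orientation if we let it act on $\R$ by the product of the signs. So the Borel construction $F_{h\Pi}$ maps to $BSO(q)$, and the transfer gives a correspondence from $F_{h\Pi}$ to $F$.

We compute $H_*(F_{h\Pi};\Q)$. The cellular complex of $F$ has one generator for each chain $c_0<\dots<c_r$ and each cell of $F_{c_0}$. The coinvariants of the signs retain the cells whose complex dimensions are all even. The group $\mathfrak S_n$ acts transitively on the chains of labellings which lie over a given chain $b^0<\dots<b^r$, and the stabilizer fixes the cells of $F_{c_0}$. So the coinvariants of $\{\pm1\}^n\rtimes\mathfrak S_n$ form the direct sum, over $a\in\N^n$ with $|a|\le n$, of the chain complexes of the posets
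$$\{b:\ b\ge a,\ |b|\le n\},$$
shifted by $4|a|$. Each of these posets has a least element. Taking finally the coinvariants of $\mathfrak S'_n$, we find that $H_*(F_{h\Pi};\Q)$ has a basis made of the cycles $\prod_j\CP^{2a_j}$, where $a$ runs over the partitions with $|a|\le n$.

Let $x_j=c_1(L_j)$, so that $P$ is the ring of symmetric polynomials in the $x_j^2$. Our basis is dual to the monomial symmetric functions. Hence the Pontryagin classes induce an isomorphism
$$P/P^{>4n}\cong H^*(F_{h\Pi};\Q).$$
In particular, $F_{h\Pi}$ has no rational cohomology above degree $2q$, so it lifts to $Y^+$. The lift is a rational homology equivalence. This gives a correspondence from $Y^+$ to $F_{h\Pi}$. The transfer gives one from $Y$ to $Y^+$.
\end{proof}

\section{Flat bundles and the lift of the universal base}\label{flat}

We now finish the proof of Theorem \ref{main}. Set $X=B\overline\Ga{}_q^\om$. This space has an action of $O(q)$ with homotopy quotient $B\Ga_q^\om$. An analytic Haefliger structure on $B$ with given normal bundle is the same thing as an equivariant map $\Fr(B)\to X$. We work simplicially, and equivariant maps are understood up to equivariant weak equivalence.

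By Haefliger's theorem \cite{haef71}, $X$ is $(q-1)$-connected; in particular it is simply connected. Let $X_p$ be its $p$-completion \cite{bk}, and let $\widehat X=\prod_pX_p$. This space is $(q-1)$-connected too.

The space $X_p$ is local for mod $p$ homology. We shall use the following consequence. Let $B'\to B$ be a map, covered by a bundle map, such that $\Fr(B')\to\Fr(B)$ is a mod $p$ homology equivalence. Then the spaces of equivariant maps from $\Fr(B)$ and $\Fr(B')$ to $X_p$ are equivalent. For oriented bundles, it is enough that $B'\to B$ be a mod $p$ homology equivalence. We shall also use that a $\Q$-vector space, viewed as a discrete group, has the mod $p$ homology of a point.

\begin{prop}\label{padic}
There is a homotopy fixed point $s$ of $O(q)$ in $\widehat X$ such that the map $\Fr(Z)\to X\to\widehat X$ is equivariantly homotopic to the constant map $s$.
\end{prop}

\begin{proof}
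We treat one prime $p$ at a time. Let $G=SO(q)$. The theorem of Jackowski, McClure and Oliver \cite[\S1]{jmo} provides a category $\mathcal R$ of orbits $G/H$ and $G$-maps, with the following properties:
\begin{itemize}
\item the sets of morphisms are finite;
\item each $H$ is an extension of a finite $p$-group by a torus, and one of them contains $T$;
\item the map $\hocolim_{\mathcal R}EG\times_G(G/H)\to BG$ is a mod $p$ homology equivalence.
\end{itemize}
Write $\delta$ for the discrete topology, and set
$$\Phi=\hocolim_{\mathcal R}\ EG^\delta\times_{G^\delta}(G/H)^\delta .$$
The homotopy fibre of $BH^\delta\to BH$ is the classifying space of a real vector space made discrete. So this map is a mod $p$ homology equivalence, and hence so is $\Phi\to BG$.

The space $\Phi\times B\{\pm1\}$ maps to $BO(q)^\delta$, and therefore carries the Haefliger structure of a flat bundle. By the remark above, the resulting equivariant map from its frame bundle to $X_p$ is homotopic to a constant map $s_p$. The map $BT^\delta\to BG^\delta$ factors through $\Phi$. So the flat structure over $BT^\delta$ also becomes homotopic to $s_p$ in $X_p$.

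It remains to compare $Z$ with $BT^\delta$. Let $\Theta^0$ be the subsystem of $\Theta(\mathrm{point})$ in which only the following arrows are kept: the constant rotations $f\in\R$ in the piece $\ell$, and the integers $\mu$ in the pieces $m$ and $r$. Let $N_c^0\subset N_c$ be the product of a copy of $\Theta^0$ for each head, with only identity arrows in the other coordinates.

The inclusion $|N^0_c|\to|N_c|$ is a mod $p$ homology equivalence. This follows by induction from the description of extensions used in the third step of Proposition \ref{key}. Indeed, up to the factor $\Z$ that we have kept, all the groups $G(\si)$ are iterated extensions of $\Q$-vector spaces, and so is the group defining $\LL$. Hence
$$Z^0=\hocolim_c|N^0_c/\Z^c|\longrightarrow Z$$
is a mod $p$ homology equivalence.

The systems $N^0_c/\Z^c$ are all contained in the single system $\R\times(\Theta^0/\Z)^n$, compatibly with $c$; a plane which is not a head goes to the piece $r$. The pieces $m$ and $r$ of $\Theta^0/\Z$ are contractible. So the realization of this single system is equivalent to its corner $(\ell,\dots,\ell)$, which is $BT^\delta$ with its flat structure. Thus the Haefliger structure of $Z^0$ is pulled back from $BT^\delta$. It follows that $\Fr(Z)\to X_p$ is homotopic to $s_p$ over $Z^0$, and hence over $Z$. Take $s=(s_p)$.
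\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a simplicial set $E$, let $\Q_1[E]\subset\Q[E]$ consist of the combinations of simplices whose coefficients add up to one. If $E$ is connected, the homotopy groups of $\Q_1[E]$ are the reduced rational homology groups of $E$. Consider the equivariant square
$$\xymatrix{X\ar[r]\ar[d]&\widehat X\ar[d]\\ \Q_1[X]\ar[r]&\Q_1[\widehat X]}$$
and let $W$ be the homotopy pullback of its right and lower arrows.

Compose the correspondence of Proposition \ref{corr} with $C_*\Fr(Z)\to C_*X$. We get an augmented morphism $C_*\Fr(Y)\to C_*X$. By Proposition \ref{padic}, its composite with $C_*X\to C_*\widehat X$ is the augmentation followed by $s$. The Dold--Kan equivalence identifies the derived category of $C_*O(q)$-modules with that of simplicial $\Q[O(q)]$-modules \cite{ss}, in which $\Q[\Fr(Y)]$ is cofibrant. So we get an equivariant map $\Fr(Y)\to\Q_1[X]$, together with a homotopy from its image in $\Q_1[\widehat X]$ to $s$. In other words, we have an equivariant map
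$$\Fr(Y)\longrightarrow W.$$

We lift it to $X$. The homotopy fibre $D$ of $X\to W$ is the total homotopy fibre of the square. For a simply connected space, the arithmetic square formed by $X\to\widehat X$ and its rationalization is homotopy cartesian \cite{ddk}. So $D$ is unchanged if the top row is replaced by $X_\Q\to\widehat X_\Q$.

For a $(q-1)$-connected rational space $E$, the Hurewicz map is bijective in degrees $\le2q-2$ and onto in degree $2q-1$. Thus the homotopy fibre of $E\to\Q_1[E]$ is $(2q-2)$-connected and rational. The space $D$ is the homotopy fibre of a map between two such spaces. Hence it is $(2q-3)$-connected, and its homotopy groups are $\Q$-vector spaces.

The obstructions to the lift lie in the groups $H^{j+1}(Y;\pi_jD)$, with local coefficients, for $j\ge2q-2$. By transfer, these embed in the corresponding groups of the universal cover $Y^+$. The latter vanish, since $Y^+$ has no rational homology above degree $4n=2q-2$. So there is an equivariant map $\Fr(Y)\to X$. That is, $Y$ lifts to $B\Ga_q^\om$.
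\end{proof}

\section{Real coefficients and consequences}\label{conseq}

\begin{proof}[Proof of Theorem \ref{iff}]
Obviously (1) implies (2). Assume (2). The Haefliger structure is then induced from a foliation of codimension $q$ on a neighbourhood of the zero section of $\nu$. The Chern--Weil homomorphism of a Bott connection for this foliation vanishes on $P^{>2q}$ at the level of forms \cite{bott}. The de Rham algebra is connected to $A_{PL}(M;\R)$ by quasi-isomorphisms, so (3) holds. Clearly (3) implies (4).

By Theorem \ref{main}, it remains to derive Bott's condition over $\Q$ in each of the following three cases.

\emph{Assume (3) and $\dim M\le4q+1$.} Choose rational representatives of the Pontryagin classes, and an extension $\varphi:P\otimes\La V\to A_{PL}(M;\R)$. A $\Q$-linear retraction $\R\to\Q$, applied to the coefficients of forms, gives a chain map $\rho:A_{PL}(M;\R)\to A_{PL}(M;\Q)$. This map is linear over $A_{PL}(M;\Q)$.

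A product of two elements of $V$ has degree at least $4q+2$. So, for a generator $v$ of degree $\le4q$, we have $dv\in P\oplus(P\otimes V)$. Hence $v\mapsto\rho\varphi(v)$ is compatible with the differentials on these generators. The obstructions to extending this morphism to the other generators lie in the cohomology of $M$ in degrees $\ge4q+2$, which is zero.

\emph{Assume (4) and $M$ formal.} A morphism from $P$ to a differential algebra is determined up to homotopy by its effect on cohomology. Under an equivalence $A_{PL}(M;\Q)\simeq H^*(M;\Q)$, our morphism therefore becomes the characteristic map $P\to H^*(M;\Q)$. By (4), this factors through $P/P^{>2q}$.

\emph{Assume (4) and $\dim M\le2q+4$.} The differential maps $V^{2q+1}$ isomorphically onto $P^{2q+2}$. By (4), our morphism extends to $P\otimes\La V^{2q+1}$. This algebra already has the cohomology of $P/P^{>2q}$ in degrees $\le2q+4$. So the differentials of the other generators have degree at least $2q+5$, and there is no further obstruction.
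\end{proof}

Corollary \ref{fol} follows from the two theorems and from the regularization theorems quoted before it. When $k\le q+1$, we have $\dim M\le2q+1$, and condition (4) is automatic.

\begin{proof}[Proof of Corollary \ref{more}]
(1) For even $q$, the ring $P$ and the ideal $P^{>2q}$ are the same in ranks $q$ and $q+1$. Apply Theorem \ref{main} to $\nu\oplus\R$.

(2) The kernel contains $P^{>2q}$ by Bott's theorem. It is not larger, because $Y^+$ lifts to $B\Ga_q^\om$.

(3) Consider the bundle over the suspension of $SO(q)$ whose clutching function is the identity. A suspension is formal, and its cup products vanish. Every element of $P^{>2q}$ is decomposable. As in the preceding proof, the bundle satisfies Bott's condition over $\Q$, so it lifts to $B\Ga_q^\om$. Equivalently, the connecting map $SO(q)\to B\overline\Ga{}_q^\om$ of the normal bundle fibration is null-homotopic.
\end{proof}

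\end{document}
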